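\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\Large\bf\noindent Critical zeros of cusp form $L$-functions without Euler product}

\vskip 0.5cm
\centerline{\begin{minipage}{4.0in}
{\small {\bf Abstract.}\quad The $L$-function of a cusp form of half-integral weight has no Euler product. We prove that if it is symmetric about the critical line and the weight is at least $\frac52$, then a positive proportion of its zeros lie on that line. For cusp forms of integral weight at least $2$ with the same symmetry, Hecke eigenforms or not, we show that the proportion exceeds an absolute constant.}
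\end{minipage}}
\vskip 0.5cm
\hrule

\section{Introduction.}

Let $k\geq 2$ be an integer or half an odd integer, and let
\[
g(z)=\sum_{n=1}^{\infty}c(n)n^{\frac{k-1}{2}}e(nz),\qquad e(z)=e^{2\pi iz},
\]
be a nonzero cusp form of weight $k$ for $\Gamma_1(N)$. When $k\notin\mathbb{Z}$ we take $4|N$ and use the theta multiplier (see \cite{Sh} for the definitions). Since $y^{k/2}|g(z)|$ is bounded on the upper half-plane $\mathcal{H}$, we have $\sum_{n\leq X}|c(n)|^2\ll X$. The series $L(s,g)=\sum c(n)n^{-s}$ continues to an entire function. We call $g$ \emph{symmetric} if
\begin{equation}\label{FE}
\Lambda(s):=\Big(\frac{\sqrt N}{2\pi}\Big)^{s}\Gamma\Big(s+\frac{k-1}{2}\Big)L(s,g)=\varepsilon_g\,\overline{\Lambda(1-\overline{s})}
\end{equation}
for some $|\varepsilon_g|=1$. Newforms of integral weight are symmetric, and so are eigenforms of the Fricke involution with real coefficients. Every cusp form is a sum of two symmetric ones.

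For symmetric $g$, the argument principle shows that $L(s,g)$ has
\[
N(T,g)\sim\frac{T}{\pi}\log T
\]
zeros with $0<\Im s\leq T$. Dividing $\varepsilon_g^{-1/2}\Lambda(\frac12+it)$ by the modulus of the factors in front of $L$, we obtain a real function $Z(t)=Z_g(t)$ with $|Z(t)|=|L(\frac12+it,g)|$. We denote by $N_0(T,g)$ the number of its sign-changes in $(0,T]$. These are the zeros of odd order on the critical line.

The method of Hardy and Littlewood \cite{HL} leads to lower bounds of order $T$ for Dirichlet series of this kind (see \cite{Le}). To gain the remaining factor $\log T$ for $\zeta(s)$, Selberg \cite{Se1} introduced a mollifier built from the Euler product, and Hafner \cite{Haf} carried this over to Hecke eigenforms of integral weight. In half-integral weight even an eigenform has no Euler product, and Yoshida's computations \cite{Yo} exhibit zeros off the critical line. Infinitely many zeros on the line were found for certain forms in \cite{MPS1} and \cite{MPS2}. Kim \cite{Ki} treated additive twists, and Ribeiro \cite{Ri} made these results quantitative. We know of no earlier lower bound in this setting that exceeds the order $T$. Our first result gives the true order of magnitude.

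\begin{thm}\label{ThmOne} If $g$ is a symmetric cusp form of half-integral weight $k\geq\frac52$, then as $T\to\infty$
\[
N_0(T,g)\gg_g T\log T .
\]
\end{thm}

No mollifier is used. The theorem comes from the following fact, which is in contrast with the log-normal behaviour of Euler products.

\begin{thm}\label{ThmTwo} For $g$ as in Theorem \ref{ThmOne} and fixed $0<q\leq2$,
\[
\int_0^T|L(\tfrac12+it,g)|^q\,dt\asymp_{g,q}T(\log T)^{q/2}.
\]
\end{thm}

When $k$ is an integer, $L(s,g)$ is a combination of a finite number $J$ of Euler products. Bombieri and Hejhal \cite{BH} showed, under the Riemann Hypothesis and a spacing hypothesis for the constituents, that almost all zeros of such combinations are on the line. Selberg \cite{Se3} obtained a positive proportion unconditionally for Dirichlet $L$-functions, and Rezvyakova \cite{Re} extended his method to degree two. The proportion given by that method tends to zero as $J$ grows. In degree one it is of order $1/(J\log J)$ in Dousselin's version \cite{Do} (see \cite{La} for recent work on that case). For cusp forms we remove the dependence on $J$.

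\begin{thm}\label{ThmThree} There is an absolute constant $\kappa>0$ such that for every symmetric cusp form $g$, of any integral weight $k\geq2$ and any level,
\[
\liminf_{T\to\infty}\frac{N_0(T,g)}{N(T,g)}\geq\kappa .
\]
\end{thm}

We have not computed $\kappa$, and weights below $2$ are not treated.

\vspace{10pt}
We now describe the proofs. As in \cite{HL} and \cite{Se1}, sign-changes are detected by comparing the integral of a function with the integral of its modulus over intervals of length $A/\log T$. After multiplication by a weight, $Z$ is the Fourier transform of the restriction of $g$ to a ray close to the real axis (compare \cite[Ch.~X]{Ti}). This is set up in Section 2. In Section 3 we show that such rays, and horocycles, equidistribute with a polynomial dependence on the level.

The main difficulty in half-integral weight is the lower bound in Theorem \ref{ThmTwo}. Following \cite{RS} we correlate $L$ with a short Dirichlet polynomial, whose fourth moment must then be bounded with no multiplicativity at our disposal. We condition on the small primes, as is done for random multiplicative functions in \cite{Har}. Once the integers with a large smooth part are removed, the conditional variance is itself a very short polynomial, and it can be tested against itself using only inner products of $g(az)$ with $g(bz)$. These vanish unless $ab$ is a square, and for that reason they are square-summable. This occupies Section 4.

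In Section 5 we use the observation of \cite{BH} that at a typical height one Euler product is much larger than the others. Each of them is the largest on a set of relative measure $1/J$, so we need Selberg's estimates on that set alone. We obtain them by inserting into the mollifier a polynomial in short sums over primes. Section 6 contains a prediction for the true proportion in Theorem \ref{ThmOne}.

Implied constants may depend on the forms unless they are said to be absolute. Terms $o(1)$ refer to $T\to\infty$ with the forms fixed.

\section{Basic proposition.}

Let $g$ be symmetric and $T$ large, and write $L=L(\frac12+it,g)$. Put
\[
\delta=\frac{k}{2T},\qquad C_k=\frac{(4\pi)^k}{\Gamma(k)},\qquad \Omega(y)=C_ky^ke^{-4\pi y},
\]
so that $\int_0^\infty\Omega(y)\,dy/y=1$. For real $u$ let $z_u=-N^{-1/2}e^{u-i\delta}=-x_u+iy_u$, and define
\[
G_0(u)=C_k^{1/2}y_u^{k/2}e(z_u),\qquad
G(u)=C_k^{1/2}y_u^{k/2}g(z_u)=\sum_n\frac{c(n)}{\sqrt n}G_0(u+\log n).
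\]
Let $\widehat G(t)=(2\pi)^{-1/2}\int G(u)e^{itu}du$. Euler's integral shows that $\widehat G_0(t)$ is a constant multiple of $(\sqrt N/2\pi)^{it}\Gamma(\frac k2+it)e^{(\frac\pi2-\delta)t}$, and that $W=|\widehat G_0|$ satisfies
\[
W(t)^2=\frac{(2\sin\delta)^k}{2\pi\Gamma(k)}\,e^{(\pi-2\delta)t}\,\big|\Gamma(\tfrac k2+it)\big|^2,\qquad \int W^2dt=\int|G_0|^2du=1 .
\]
Since $g$ is cuspidal at $0$ and $\infty$, $G$ decays faster than any exponential in both directions. Integrating termwise for $\Re(it)>\frac12$ and continuing analytically gives $\widehat G=L\widehat G_0$. Thus $\widehat G$ equals $WZ$ up to a constant of modulus one.

We regard $t$ as a random variable with density $W^2$. For a fixed $A\geq1$ put $H=A/\log T$, and let $h,h'$ be uniform in $[0,H]$, with $t,h,h'$ independent. We write $\Pb$ and $\E$ for probability and expectation, and $\E_h$ for the average over $h$ alone. As $W'/W$ is bounded,
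\begin{equation}\label{Wshift}
W(t+h)=(1+O(H))W(t)\quad\text{uniformly in }t .
\end{equation}

By a \emph{Dirichlet polynomial} we mean a finite sum $w(t)=\sum_rw_rr^{-it}$ over positive rationals $r$. Its \emph{size} is the largest among $\sum|w_r|$ and the numerators and denominators of the $r$ that occur. The size of a product is at most the product of the sizes. Let $\xi(p)$ be independent and uniform on the unit circle, extended multiplicatively to the positive rationals. We put $w(\xi)=\sum w_r\xi(r)$ and denote expectation over $\xi$ by $\EE$, so that $\EE w=w_1$. Finally let
\[
G_w(u)=\sum_rw_rG(u+\log r),\qquad Y_w(t,h)=\frac{(WwZ)(t+h)}{W(t)} .
\]

\begin{prop}\label{Basic}
{\rm (i)} If $w$ has size at most $T^{1/10}$, then
\[
\E w=\EE w+O(T^{-1/2}),\qquad \E[wL]=\sum_nw_{1/n}\frac{c(n)}{\sqrt n}+O(T^{-1/2}).
\]
{\rm (ii)} If $w$ is real-valued, then $|G_w|$ is even and
\[
\E Y_w^2=\E(wZ)^2=\int|G_w|^2du,\qquad
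\E(\E_hY_w)^2\leq\int\min\Big(1,\frac{4}{H^2u^2}\Big)|G_w|^2du .
\]
\end{prop}

\begin{proof} Up to a constant of modulus one, $\widehat G_w$ is the real function $WwZ$. So (ii) follows from Plancherel's theorem.

For (i), put $\alpha=e^{i(\frac\pi2-\delta)}$. For $r\neq1$ we have
\[
|\E r^{it}|=\Big|\int G_0(u)\overline{G_0(u+\log r)}\,du\Big|
=\Big(\frac{2\sqrt r\sin\delta}{|\alpha+r\overline\alpha|}\Big)^k\leq\Big(\frac{2\delta\sqrt r}{|1-r|}\Big)^k ,
\]
which gives the first formula. Likewise
\[
\E[\nu^{it}L]=\int G(u)\overline{G_0(u+\log\nu)}\,du=\sum_n\frac{c(n)}{\sqrt n}\,\E(\nu/n)^{it},
\]
the interchange being valid because $\sum|c(n)|n^{-(k+1)/2}<\infty$. Suppose that $\nu$ has numerator and denominator at most $R=T^{1/10}$, and that $n\neq\nu$. Then $\sqrt{n\nu}/|n-\nu|$ is at most $2R^2$ for $n\leq2R$, and at most $2\sqrt{R/n}$ for $n>2R$. Since $k\geq2$, these terms contribute $O(T^{-1})$, and the second formula follows.
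\end{proof}

The next two lemmas turn mean values into zeros.

\begin{lem}\label{Detect} Given $a,B>0$ there is $c_0=c_0(a,B)>0$ with the following property. Let $Y(t,h)$ be real, let $E$ be an event depending only on $t$, and suppose that for some $\lambda>0$
\[
\Pb(E)\leq\lambda,\qquad \E[1_E|Y|]\geq a\lambda,\qquad \E Y^2\leq B\lambda,\qquad \E(\E_hY)^2\leq\tfrac14a^2\lambda .
\]
Then, with probability at least $c_0\lambda$, $E$ occurs, $Y(t,h)>\frac a{16}$ and $Y(t,h')<-\frac a{16}$.
\end{lem}

\begin{proof} Let $Y_\pm$ be the positive and negative parts of $Y$, and put
\[
m(t)=\min(\E_hY_+,\E_hY_-)=\tfrac12\big(\E_h|Y|-|\E_hY|\big),\qquad q(t)=\E_hY^2 .
\]
By Cauchy's inequality $\E[1_Em]\geq a\lambda/4$ and $m\leq\sqrt q$. Let $R=16B/a$. The points with $m<a/8$ contribute at most $a\lambda/8$ to $\E[1_Em]$, and those with $q>R^2$ at most $B\lambda/R=a\lambda/16$. Hence the rest of $E$ has probability at least $a\lambda/(16R)$. For $t$ in that set,
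\[
\frac a8\leq\E_hY_\pm\leq\frac a{16}+R\,\big(\E_h1_{\pm Y>a/16}\big)^{1/2}.
\]
So we may take $c_0=(a/16R)^5$.
\end{proof}

\begin{lem}\label{Count} Suppose that for all large $T$ the probability that $Z$ changes sign in $[t,t+H]$ is at least $c>0$. Then $N_0(X,g)\gg c^2A^{-1}X\log X$ for all large $X$, with an absolute implied constant.
\end{lem}

\begin{proof} By Stirling's formula, for $t\geq\sqrt T$ we have $W(t)^2=(1+o(1))\,p_T(t)$, where
\[
p_T(t)=\frac{(k/T)^k\,t^{k-1}e^{-kt/T}}{\Gamma(k)}
\]
is a probability density with mean $T$. So $t$ falls outside $[\sqrt T,3T/c]$ with probability at most $c/2$. By (\ref{Wshift}), the sign-changes $\gamma$ of $Z$ therefore satisfy
\[
2H\sum_{0<\gamma\leq4T/c}p_T(\gamma)\geq\frac c2 .
\]
Divide by $H$ and integrate over $cX/8\leq T\leq cX/4$. The lemma follows, since $\int_0^\infty p_T(\gamma)\,dT=k/(k-1)\leq2$.
\end{proof}

\section{Equidistribution of horocycles and rays.}

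If $F$ is a bounded function on $\mathcal H$ invariant under a congruence subgroup, $\langle F\rangle$ denotes its mean value on the quotient. The following is Margulis' deduction of equidistribution from mixing. We include the proof because we need the dependence on the level.

\begin{thm}\label{Equi} There is an absolute constant $0<\eta<1$ with the following property. Let $F$ be smooth and $\Gamma_1(Q)$-invariant, with $|F|\leq1$ and hyperbolic gradient at most $1$. Then for $y>0$ and any interval $I$ of length at most $1$,
\begin{equation}\label{horo}
\int_IF(x+iy)\,dx=|I|\langle F\rangle+O(Qy^\eta).
\end{equation}
Moreover, if $0<\delta\leq\frac12$ and $0<X\leq1/\delta$, then
\begin{equation}\label{ray}
\int_X^{eX}F(-x+ix\tan\delta)\,\frac{dx}x=\langle F\rangle+O\big(Q(1+X^{-1})(\delta X)^{\eta/2}\big).
\end{equation}
\end{thm}

\begin{proof} We may assume that $y\leq1$ and $I\subset[0,2]$. Let $\Gamma$ be the image of $\Gamma_1(Q)$ in $PSL(2,\mathbb R)$. Let $n_x$ and $\overline n_s$ be the upper and lower unipotent matrices, and let $a_y={\rm diag}(y^{1/2},y^{-1/2})$. Selberg's bound $\lambda_1\geq\frac3{16}$ \cite{Se2} implies the following decay of matrix coefficients (see \cite[\S9]{Ve}). For $\Xi$ smooth and compactly supported on $\Gamma\backslash PSL(2,\mathbb R)$,
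\[
\int\big(F(\alpha a_yi)-\langle F\rangle\big)\,\Xi(\alpha)\,d\alpha\ll y^{\eta_0}\|F\|_2\,\mathcal S(\Xi).
\]
Here $\mathcal S$ is an $L^2$-Sobolev norm of fixed order, the Haar measure is fixed, and $\eta_0>0$ and the implied constant are absolute. Note that $\|F\|_2\ll Q$.

For $0<\epsilon\leq1$, let $\beta\geq0$ be a bump function of mass one, rescaled to have support in $[-\epsilon,\epsilon]$. Let $\Xi\,d\alpha$ be the image of the measure $(1_I*\beta)(x)\beta(v)\beta(s)\,dx\,dv\,ds$ under $\alpha=\Gamma n_xa_{e^v}\overline n_s$. These matrices lie in a fixed compact set and $\Gamma\subset PSL(2,\mathbb Z)$, so $\mathcal S(\Xi)\ll\epsilon^{-C}$ with $C$ absolute. The point $\alpha a_yi=n_xa_ya_{e^v}\overline n_{sy}i$ is at distance $O(\epsilon)$ from $x+iy$. Hence the error in (\ref{horo}) is $O(\epsilon+Q\epsilon^{-C}y^{\eta_0})$, and we take $\epsilon$ to be a small power of $y$.

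For (\ref{ray}), cut $[X,eX]$ into equal intervals of length $\ell\asymp\min(1,X)(\delta X)^{\eta/2}$, with $\ell\leq 1$. Freezing $1/x$ and the imaginary part on each of them costs $O(\ell/X)$ in total. Applying (\ref{horo}) to each costs $O(Q(\delta X)^\eta/\ell)$ in total.
\end{proof}

For any cusp form $g$ on $\Gamma_1(N)$ and coprime positive integers $a,b$, put
\[
F_{a,b}(z)=C_k(ab)^{k/2}y^kg(az)\overline{g(bz)} .
\]
This function is $\Gamma_1(Nab)$-invariant. Since $g\ll y^{-k/2}$, and so $g'\ll y^{-k/2-1}$, both $F_{a,b}$ and its hyperbolic gradient are bounded independently of $a$ and $b$. Taking $I=[0,1]$ in (\ref{horo}) gives
\begin{equation}\label{RS}
\sum_{l\geq1}\frac{c(bl)\overline{c(al)}}{l\sqrt{ab}}\,\Omega(ably)=\langle F_{a,b}\rangle+O(aby^\eta).
\end{equation}

We fix once and for all a smooth function $\psi$ with $0\leq\psi\leq1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. We write $\psi(x)=\int\check\psi(v)e^{ivx}dv$.

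\section{Sign-changes of $Z(t)$: half-integral weight.}

In this section $k\geq\frac52$ is half an odd integer. We denote by $n_P$ the largest divisor of $n$ composed of primes $p\leq P$.

\subsection{Correlations of the coefficients.}

\begin{lem}\label{Half} Let $g$ be a cusp form of weight $k$ for $\Gamma_1(N)$, symmetric or not. Then
\begin{itemize}
\item[{\rm (i)}] the sum of $|\langle F_{a,b}\rangle|^2$ over coprime $a,b$ with $(ab,N)=1$ is finite;
\item[{\rm (ii)}] for $2\leq P\leq y^{-\eta/3}$,
\[
\sum_{(n,N)=1}\frac{|c(n)|^2}{n}\,\Omega(ny)\log n_P\ll\log P .
\]
\end{itemize}
\end{lem}

\begin{proof} The form $g$ is a sum of forms on $\Gamma_0(N)$, each with a character $\chi$, which are eigenfunctions of the operators $T(p^2)$ for $p\nmid N$. For such a form, by \cite{Sh},
\[
c(p^2l)=\Big(\lambda_p-\chi(p)\Big(\frac{(-1)^{k-1/2}l}{p}\Big)p^{-1/2}\Big)c(l)-\chi(p)^2c(l/p^2).
\]
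Its Shimura lift is cuspidal since $k\geq\frac52$, so by \cite{De} the roots of $x^2-\lambda_px+\chi(p)^2$ have modulus one. Solving the recurrence gives $|c(p^{2j}l)|\leq2(j+1)(|c(l)|+|c(l/p^2)|)$. Hence, with $\tau$ the divisor function, every cusp form satisfies
\begin{equation}\label{squares}
\sum_{l\leq X}|c(m^2l)|^2\ll\tau(m)^6X\qquad\text{for }(m,N)=1 .
\end{equation}
Letting $y\to0$ in (\ref{RS}) and using Cauchy's inequality, we get for $(ab,N)=1$
\begin{equation}\label{Fsq}
\langle F_{a^2,b^2}\rangle\ll\frac{\tau(ab)^3}{ab}.
\end{equation}
Next suppose that $ab$ is prime to $N$ and is not a square. Choose $d>0$ with $d\equiv1\pmod N$ and $(\frac{ab}d)=(\frac d{ab})=-1$, and take $\gamma\in\Gamma_1(N)$ with bottom row $(Nab,d)$. The theta multiplier gives $F_{a,b}(\gamma z)=(\frac{Nb}d)(\frac{Na}d)F_{a,b}(z)=-F_{a,b}(z)$. Thus $\langle F_{a,b}\rangle=0$, and (i) follows from (\ref{Fsq}).

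In (ii) we may assume that $g$ has a character on $\Gamma_0(N)$. For $p\nmid N$ and $z=x+iy$,
\[
\sum_{p|n}\frac{|c(n)|^2}n\,\Omega(ny)=\frac1p\sum_{j=0}^{p-1}\int_0^1C_ky^kg\Big(z+\frac jp\Big)\overline{g(z)}\,dx ,
\]
and the integrands are $\Gamma_1(Np^2)$-invariant. For $\alpha\in GL^+(2,\mathbb Q)$ let $g|\alpha$ be the unitary slash action, with any choice of branch. The number $|\langle y^k(g|\alpha)\overline g\rangle|$ depends only on the double coset $\Gamma_0(N)\alpha\Gamma_0(N)$. For $p\nmid j$, the matrices $\big(\begin{smallmatrix}p&j\\0&p\end{smallmatrix}\big)$ and $\big(\begin{smallmatrix}p^2&0\\0&1\end{smallmatrix}\big)$ lie in the same double coset. So the mean value of the $j$th integrand has modulus $|\langle F_{p^2,1}\rangle|\ll1/p$. By (\ref{horo}), the sum above is $\ll p^{-1}+p^2y^\eta\ll p^{-1}$ for $p\leq P$.

By (\ref{squares}), the corresponding sum over $p^{2j}|n$ is $\ll(j+1)^6p^{-2j}$ for every $j\geq1$. The exponent of $p$ in $n$ is at most $1_{p|n}+2\sum_{j\geq1}1_{p^{2j}|n}$. Multiplying by $\log p$ and summing over $p\leq P$ gives (ii).
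\end{proof}

\subsection{A lower bound for the first moment.}

\begin{prop}\label{First} If $g$ is symmetric, then $\E|L|\gg\sqrt{\log T}$.
\end{prop}

\begin{proof} Choose $n_0$, composed of primes dividing $N$, so that
\[
c^*(n)=c(n_0n)1_{(n,N)=1}
\]
is not identically zero. By \cite[\S1]{Sh}, these are the normalized coefficients of a cusp form $g^*$ of weight $k$ whose level is a power of $N$. We apply (\ref{RS}) and Lemma \ref{Half} to $g^*$, and write $F^*_{a,b}$ for its functions $F_{a,b}$. Let
\[
X=T^{1/200},\qquad R=X^{\eta/3},\qquad P=R^{1/K},\qquad
\phi(n)=\int_{X^{-2}}^{X^{-1}}\Omega(ny)^{1/2}\,\frac{dy}y ,
\]
where $K$ is a large constant depending on $g$. Define
\[
D=\sum_{n\leq X^3}\frac{c^*(n)\phi(n)}{n^{1/2+it}},\qquad
\widetilde D=\sum_{n\leq X^3}\frac{c^*(n)\phi(n)}{n^{1/2+it}}\,\psi\Big(\frac{\log n_P}{\log R}\Big).
\]
We have $\phi(n)\ll\exp(-n/X^2)$, so the condition $n\leq X^3$ can be dropped with a negligible error whenever convenient. We shall prove that
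\begin{equation}\label{two}
\big|\E\big[n_0^{it}\overline{\widetilde D}L\big]\big|\gg\log T,\qquad \E|\widetilde D|^4\ll\log^2T .
\end{equation}

By Proposition \ref{Basic}(i), the first expectation is
\[
n_0^{-1/2}\sum_n\frac{|c^*(n)|^2}n\,\phi(n)\,\psi\Big(\frac{\log n_P}{\log R}\Big)+o(1).
\]
Now $\psi(x)\geq1-2x$ for $x\geq0$. So (\ref{RS}) and Lemma \ref{Half}(ii) give, for $y\leq X^{-1}$,
\[
\sum_n\frac{|c^*(n)|^2}n\,\Omega(ny)\,\psi\Big(\frac{\log n_P}{\log R}\Big)\geq\langle F^*_{1,1}\rangle-O(K^{-1})-o(1).
\]
We fix $K$ so that this exceeds $\frac12\langle F^*_{1,1}\rangle>0$. Since $\Omega^{1/2}\gg\Omega$, integration over $y$ gives the first half of (\ref{two}).

For the second half it is enough, by Proposition \ref{Basic}(i), to bound $\EE|\widetilde D|^4$. For coprime $a,b$ we have
\[
\Omega(bly)^{1/2}\Omega(aly')^{1/2}=\Big(\frac{2\sqrt{abyy'}}{by+ay'}\Big)^k\,\Omega\Big(l\,\frac{by+ay'}2\Big).
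\]
The integral of the first factor on the right over $[X^{-2},X^{-1}]^2$, against $dy\,dy'/yy'$, is $O(\log X)$. Hence by (\ref{RS})
\[
\EE\big[|D|^2\xi(a/b)\big]=\sum_{al,\,bl\leq X^3}\frac{c^*(bl)\overline{c^*(al)}}{l\sqrt{ab}}\,\phi(bl)\phi(al)\ll\big(|\langle F^*_{a,b}\rangle|+abX^{-\eta}\big)\log X ,
\]
and the left side vanishes unless $(ab,N)=1$. Lemma \ref{Half}(i) and Cauchy's inequality now show that
\begin{equation}\label{test}
\EE\big[|D|^2w\big]\ll\big(\EE|w|^2\big)^{1/2}\log X
\end{equation}
for every $w$ supported on rationals with numerator and denominator at most $R$.

Write $\widetilde D(\xi)=\sum_m\beta_m\xi(m)$, where $m\leq X^3$ has no prime factor up to $P$, and $\beta_m$ depends only on the $\xi(p)$ with $p\leq P$. The conditional expectation of $|\widetilde D|^2$ given these variables is
\[
V=\sum_m|\beta_m|^2\geq0 .
\]
A product $mm'$ has at most $6\log X/\log P=O(1)$ prime factors, and hence $O(1)$ divisors. Expanding $\widetilde D^2$ and applying Cauchy's inequality to each coefficient, we find that $\EE|\widetilde D|^4\ll\EE V^2$.

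Let $\xi_v(p)=\xi(p)p^{iv/\log R}$ for $p\leq P$, and $\xi_v(p)=\xi(p)$ otherwise. Then $\widetilde D(\xi)=\int\check\psi(v)D(\xi_v)\,dv$, and the map $\xi\mapsto\xi_v$ preserves the measure. Since $V\geq0$,
\[
\EE V^2=\EE\big[|\widetilde D|^2V\big]\ll\int|\check\psi(v)|\,\EE\big[|D(\xi)|^2V(\xi_{-v})\big]\,dv .
\]
Each $\beta_m$ involves only integers up to $R$, so (\ref{test}) applies to $w(\xi)=V(\xi_{-v})$. Thus $\EE V^2\ll(\EE V^2)^{1/2}\log X$, which completes the proof of (\ref{two}).

Finally, $|G(u)|\ll e^{-\pi y_u}$ with $y_u\gg e^u/T$, and $|G|$ is even. Proposition \ref{Basic}(ii) therefore gives
\begin{equation}\label{second}
\E|L|^2\ll\log T .
\end{equation}
By H\"older's inequality,
\[
\log T\ll\E|L\widetilde D|\leq(\E|L|)^{1/2}(\E|L|^2)^{1/4}(\E|\widetilde D|^4)^{1/4}\ll(\E|L|)^{1/2}(\log T)^{3/4},
\]
and the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{ThmOne}.} Take $w=1$ and $Y=Y_1/\sqrt{\log T}$. By Proposition \ref{First}, (\ref{Wshift}) and (\ref{second}), there are $a,B>0$ independent of $A$ such that $\E|Y|\geq a$ and $\E Y^2\leq B$ for large $T$. Since $G\ll1$, Proposition \ref{Basic}(ii) gives
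\[
\E(\E_hY)^2\ll\frac1{H\log T}=\frac1A .
\]
For $A$ large, Lemma \ref{Detect} applies with $\lambda=1$ and $E$ the whole space. The theorem follows from Lemma \ref{Count}. \qed

\vspace{10pt}
\noindent{\bf Proof of Theorem \ref{ThmTwo}.} On $[T,2T]$ we have $W^2\gg1/T$. So the upper bound follows from (\ref{second}), H\"older's inequality and dyadic summation. By Proposition \ref{First}, (\ref{second}) and Cauchy's inequality, $\Pb(|L|\geq c\sqrt{\log T})\geq c$ for some $c>0$. As in the proof of Lemma \ref{Count}, a probability of at least $c/2$ comes from $[\sqrt T,3T/c]$, where $W^2\ll1/T$. This gives the lower bound. \qed

\section{Sign-changes of $Z(t)$: integral weight.}

From now on $k\geq2$ is an integer. For a newform $f$ with normalized coefficients $\lambda_f(n)$, the local roots satisfy $|\alpha_p|,|\beta_p|\leq1$ by \cite{De}. We put
\[
L_P(\xi)=\prod_{p\leq P}\Big(1-\frac{\alpha_p\xi(p)}{\sqrt p}\Big)^{-1}\Big(1-\frac{\beta_p\xi(p)}{\sqrt p}\Big)^{-1}.
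\]
The density $W^2$ does not depend on the level, so all forms of weight $k$ share the same probability space.

\subsection{Mean values with a weight.}

Put $\theta=\eta/100$.

\begin{prop}\label{Mean} Let $g=f$ be a newform, and let $P\leq T$ tend to infinity with $T$. Let $w$ be a real-valued Dirichlet polynomial of size at most $T^\theta$ which involves only primes up to $P$. Put $\Delta=\log T/\log P$ and $\mathcal M=\EE|wL_P|^2$. Then, with absolute implied constants and $T$ large,
\[
\E Y_w^2\ll\Delta^4\mathcal M+o(1),\qquad \E(\E_hY_w)^2\ll A^{-1}\Delta^4\mathcal M+o(1).
\]
\end{prop}

\begin{proof} We have
\[
G_w(u)=\sum_\nu b(\nu)G_0(u+\log\nu),\qquad b(\nu)=\sum_{rn=\nu}\frac{w_r\lambda_f(n)}{\sqrt n}.
\]
Write $\nu=\nu_0m$, where the rational $\nu_0$ is composed of primes up to $P$ and the integer $m$ is composed of larger primes. Then
\begin{equation}\label{factor}
b(\nu)=b(\nu_0)\frac{\lambda_f(m)}{\sqrt m},\qquad\sum_{\nu_0}|b(\nu_0)|^2=\mathcal M .
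\end{equation}
Let $U=\lfloor\frac12\log T\rfloor$. We treat $0\leq u\leq U+1$ and $u\geq U+1$ separately.

For $r,r'$ occurring in $w$, write $r=a_1q$ and $r'=a_2q$ with coprime integers $a_1,a_2\leq T^{2\theta}$, so that $T^{-3\theta}\leq q\leq T^\theta$. Then $G(u+\log r)\overline{G(u+\log r')}=F_{a_1,a_2}(qz_u)$. For $0\leq v\leq U$ we apply (\ref{ray}) with $X=qx_v$, and obtain
\[
\int_v^{v+1}|G_w|^2du=\rho(w)+O\big(T^{9\theta+(\theta-\frac12)\eta/2}\big)=\rho(w)+O(T^{-\theta}),
\]
where $\rho(w)=\sum w_r\overline{w_{r'}}\langle F_{a_1,a_2}\rangle$. By (\ref{RS}), $\sum|b(\nu)|^2\Omega(\nu y)$ tends to $\rho(w)$ as $y\to0$ with $w$ fixed. Integrating against $\sigma y^{\sigma-1}dy$ gives
\[
\rho(w)=\lim_{\sigma\to0^+}\sigma\sum_\nu|b(\nu)|^2\nu^{-\sigma}.
\]
We use (\ref{factor}) both for $w$ and for the polynomial $1$, and conclude that $\rho(w)=\mathcal M\rho(1)/\EE|L_P|^2$. Also $\EE|L_P|^2\geq\sum_{n\leq P}|\lambda_f(n)|^2/n\sim\rho(1)\log P$, by the Rankin--Selberg theorem. Hence
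\begin{equation}\label{bulk}
\int_v^{v+1}|G_w|^2du\leq\frac{2\Delta\mathcal M}{\log T}+O(T^{-\theta}),\qquad0\leq v\leq U .
\end{equation}

For the remaining range we majorize by a smooth cutoff which rises from $0$ to $1$ on $[U,U+1]$. On its support $x_u\gg T^{1/2}$ and $y_u\gg T^{-1/2}$, so the terms with $\nu>T^{3/4}$ are negligible. In the variable $x=x_u$, a cross term is the integral of $e((\nu'-\nu)x)$ against an amplitude whose $j$th derivative is $O_j(x^{-j-1})$. Distinct $\nu,\nu'$ differ by at least $T^{-2\theta}$, so repeated integration by parts shows that these terms are also negligible. The diagonal gives, by (\ref{factor}),
\begin{equation}\label{edge}
\int_{U+1}^\infty|G_w|^2du\leq\mathcal M\prod_{P<p\leq T}\Big(1+\frac4p+O(p^{-2})\Big)+o(1)\ll\Delta^4\mathcal M+o(1).
\end{equation}
We insert (\ref{bulk}) and (\ref{edge}) into Proposition \ref{Basic}(ii). The sum of $\min(1,4/(Hv)^2)$ over integers $v\geq0$ is $O(\log T/A)$, and in the range of (\ref{edge}) this weight is at most $16/A^2$. Both estimates follow.
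\end{proof}

\subsection{The mollifiers.}

By the theory of newforms, $L(s,g)$ is a sum of $L$-functions of distinct newforms $f_j$ of weight $k$, each multiplied by a finite Dirichlet series. Put $Z_j=Z_{f_j}$. Since $Z_g$ and the $Z_j$ are real, on taking real parts and discarding terms that vanish we get
\begin{equation}\label{comb}
Z_g(t)=\sum_{j=1}^Jc_j(t)Z_j(t),
\end{equation}
where $J\geq1$ and each $c_j$ is a nonzero real trigonometric polynomial with real frequencies. Let
\[
\LL=\log\log T,\qquad P_0=T^{1/\LL^3},\qquad P=T^{\theta/3},
\]
and define
\[
\Pi_j(t)=\sum_{p\leq P_0}\frac{\lambda_{f_j}(p)}{p^{1/2+it}},\qquad S_j=\frac{\Re\Pi_j}{\sqrt{\LL/2}},\qquad S=(S_1,\dots,S_J).
\]
Rankin--Selberg theory and Deligne's bound give
\[
\sum_{p\leq P_0}\frac{\lambda_{f_i}(p)\overline{\lambda_{f_j}(p)}}p=(1_{i=j}+o(1))\LL .
\]
So the moments of $S(\xi)$ tend to those of the standard Gaussian measure $\mu$ on $\mathbb R^J$. By Proposition \ref{Basic}(i), the same holds for $S(t)$. The same proposition gives $\E|S(t+h)-S(t)|^2\to0$, because $H\log P_0\to0$.

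Write $L(s,f_j)^{-1/2}=\sum m_j(n)n^{-s}$, so that $|m_j(n)|\leq1$, and let
\[
M_j(t)=\sum_n\frac{m_j(n)}{n^{1/2+it}}\,\psi\Big(\frac{\log n}{\log P}\Big).
\]
With $\xi_v(p)=\xi(p)p^{iv/\log P}$, and with $L_P$ formed from $f_j$, we have
\begin{equation}\label{Mint}
M_j(\xi)=\int\check\psi(v)L_P(\xi_v)^{-1/2}dv .
\end{equation}
We shall repeatedly use Hoeffding's inequality: for independent real $U_p$ of mean zero with $|U_p|\leq u_p$,
\begin{equation}\label{Hoef}
\EE\exp\Big(\sum_pU_p\Big)\leq\exp\Big(\frac12\sum_pu_p^2\Big).
\end{equation}

\begin{lem}\label{Moll} There is an absolute constant $B\geq1$ with the following property. Let $\Phi$ be a fixed real polynomial on $\mathbb R^J$, let $w=\Phi(S)|M_j|^2$, and form $Y_w$ with $Z_j$. Then
\[
\E Y_w^2\leq B\int\Phi^2d\mu+o(1),\qquad \E(\E_hY_w)^2\leq\frac BA\int\Phi^2d\mu+o(1),
\]
and $\E|Y_w|\geq\int\Phi\,d\mu-o(1)$.
\end{lem}

\begin{proof} We have $|wZ_j|=|\Phi(S)M_j^2L(\frac12+it,f_j)|$. The formal Dirichlet series $M_j^2L(s,f_j)$ has first coefficient $1$ and no other terms with $n\leq\sqrt P$, while $\Phi(S)$ has size $T^{o(1)}$. So Proposition \ref{Basic}(i) gives
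\[
\E\big[\Phi(S)M_j^2L(\tfrac12+it,f_j)\big]=\EE\Phi(S)+o(1).
\]
With (\ref{Wshift}), this proves the last assertion.

For the others we use Proposition \ref{Mean}, in which $\Delta=3/\theta$ is absolute. By (\ref{Mint}) and H\"older's inequality,
\[
\mathcal M\ll\int|\check\psi(v)|\,\EE\Big[\Phi(S)^2\Big|\frac{L_P(\xi)}{L_P(\xi_v)}\Big|^2\Big]dv ,
\]
with an absolute constant. The logarithm of the factor at $p$ in the ratio has mean zero, and is bounded by an absolute multiple of
\[
u_p=p^{-1/2}\min\Big(1,\frac{|v|\log p}{\log P}\Big).
\]
We have $\sum_{p\leq P}u_p^2\ll\log(2+|v|)$, and $\sum_{p\leq P_0}u_p^2\to0$ for fixed $v$. The product over $p>P_0$ is independent of $S$, and by (\ref{Hoef}) its mean is at most $(2+|v|)^C$ with $C$ absolute. The product over $p\leq P_0$ has $L^2$-norm at most $(2+|v|)^C$. It tends to $1$ in $L^2$ for fixed $v$, by (\ref{Hoef}) and Jensen's inequality. Dominated convergence gives $\mathcal M\ll\int\Phi^2d\mu+o(1)$, again with an absolute constant.
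\end{proof}

\begin{lem}\label{Size} There is a constant $C$ such that, with probability $1-o(1)$, for every $j$
\[
|Z_j(t)|\leq\LL^Ce^{\Re\Pi_j(t)},\qquad|M_j(t)|^2\leq\LL^Ce^{-\Re\Pi_j(t)} .
\]
\end{lem}

\begin{proof} Let $\mathcal E_\pm=\sum_{l\leq\ell}(\pm\Pi_j/2)^l/l!$ with $\ell=\lceil\LL^2\rceil$. These polynomials have size $T^{o(1)}$, and
\begin{equation}\label{trunc}
|\mathcal E_\pm-e^{\pm\Pi_j/2}|\leq2^{-\ell}e^{|\Pi_j|}.
\end{equation}
With probability $1-o(1)$ we have $|\Pi_j(t)|\leq\LL$, and then $\mathcal E_\pm\sim e^{\pm\Pi_j/2}$. By Markov's inequality it suffices to show that
\[
\E\big(|\mathcal E_-|^2Z_j\big)^2+\E|\mathcal E_+M_j|^2\leq\LL^{O(1)}.
\]
Apply Proposition \ref{Mean}, with $P_0$ in place of $P$ and $\Delta=\LL^3$, to the first term, and Proposition \ref{Basic}(i) to the second. We are left to bound $\EE|\mathcal E_-^2L_{P_0}|^2$ and $\EE|\mathcal E_+M_j|^2$.

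By (\ref{Mint}) and (\ref{Hoef}), each fixed moment over $\xi$ of $e^{|\Pi_j|}$, $L_{P_0}$ or $M_j$ is at most $(\log T)^{O(1)}$. So (\ref{trunc}) allows us to replace $\mathcal E_\pm$ by $e^{\pm\Pi_j/2}$. Now (\ref{Hoef}) gives $\EE|e^{-\Pi_j}L_{P_0}|^2\ll1$, since the logarithm of each local factor is $O(1/p)$. Also
\[
\EE|e^{\Pi_j/2}M_j|^2\ll\int|\check\psi(v)|\,\EE\big|e^{\Pi_j}/L_P(\xi_v)\big|\,dv\leq\LL^{O(1)},
\]
because here the local logarithms are $O(u_p+1/p)$ for $p\leq P_0$ and $O(p^{-1/2})$ for $P_0<p\leq P$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmThree}.}

Take $A=64B$, with $B$ as in Lemma \ref{Moll}. Let $\mathcal C_j\subset\mathbb R^J$ be the cone in which the $j$th coordinate is strictly the largest, and let $E_j$ be the event $S(t)\in\mathcal C_j$. These events are disjoint, and $\Pb(E_j)\to\mu(\mathcal C_j)=1/J$.

Fix $j$, and let $\epsilon>0$ be small in terms of $J$. Choose a real polynomial $\Phi$ within $\epsilon$ of $1_{\mathcal C_j}$ in $L^2(\mu)$. The convergence of the moments of $S$, together with $S(t+h)-S(t)\to0$, gives
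\begin{equation}\label{Phi}
\E\big(\Phi(S(t+h))-1_{E_j}\big)^2\leq\epsilon^2+o(1).
\end{equation}
Let $Y=Y_w$ be as in Lemma \ref{Moll}. By Cauchy's inequality, (\ref{Phi}) and the case $\Phi=1$ of that lemma, the complement of $E_j$ contributes at most $\epsilon\sqrt B+o(1)$ to $\E|Y|$. Hence for large $T$
\[
\E[1_{E_j}|Y|]\geq\frac1{2J},\qquad\E Y^2\leq\frac{2B}J,\qquad\E(\E_hY)^2\leq\frac1{32J}.
\]
Lemma \ref{Detect} applies with $\lambda=2/J$ and $a=\frac14$, and its constant $c_0$ is absolute. So with probability at least $2c_0/J$, the event $E_j$ occurs, $Y(t,h)>\frac1{64}$ and $Y(t,h')<-\frac1{64}$.

We now discard an event of probability $O(\epsilon^2)+o(1)$, so that the following hold at both of the points $t+h$ and $t+h'$:
\begin{itemize}
\item[(a)] $\frac12\leq\Phi(S)\leq\frac32$;
\item[(b)] the bounds of Lemma \ref{Size};
\item[(c)] $\Re\Pi_j-\Re\Pi_i\geq\LL^{1/4}$ for all $i\neq j$;
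\item[(d)] $|c_j|\geq1/\LL$.
\end{itemize}
For (a) we use (\ref{Phi}), and for (b) we use (\ref{Wshift}). Condition (c) can be imposed because the boundary of $\mathcal C_j$ has $\mu$-measure zero. For (d), note that the translates of $c_j$ lie in a compact family of nonzero real-analytic functions. Thus the set where $|c_j|<1/\LL$ has measure $o(1)$ in every unit interval, uniformly, while $W$ varies by a bounded factor on such an interval.

By (a), $Z_j$ has opposite signs at the two points. By (a) and (b), at both of them
\[
|Z_j|\gg|M_j|^{-2}\geq\LL^{-C}e^{\Re\Pi_j}.
\]
By (b), (c) and (d), the sum of the other terms in (\ref{comb}) is then $o(|c_jZ_j|)$. Moreover $c_j$ has the same sign at both points, since $c_j'$ is bounded and $H\LL\to0$. Therefore $Z_g$ changes sign in $[t,t+H]$.

If $\epsilon$ is small enough, this happens on a part of $E_j$ of probability at least $c_0/J$. Summing over $j$, we see that $Z_g$ changes sign in $[t,t+H]$ with probability at least $c_0$. Since $c_0$ and $A$ are absolute, Lemma \ref{Count} completes the proof. \qed

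\section{A probabilistic model.}

This section is heuristic, and nothing above depends on it. By Theorem \ref{Equi}, the local mean square of $G(u)$ is nearly constant for $|u|\leq\log T$, and it is negligible beyond that range. So at height $T$ the function $Z$ has a flat spectrum on $[-\log T,\log T]$.

In half-integral weight, the proof of Proposition \ref{First} suggests that the small primes alter the variance of $Z$ only by a factor of bounded mean square, which varies slowly on the scale $1/\log T$. It is then natural to model $Z$ locally by a stationary Gaussian process with this spectrum. The Kac--Rice formula (see \cite{EK}) gives a density of real zeros equal to
\[
\frac1\pi\Big(\frac1{2\log T}\int_{-\log T}^{\log T}u^2\,du\Big)^{1/2}=\frac{\log T}{\pi\sqrt3}.
\]
We therefore expect that $N_0(T,g)/N(T,g)\to1/\sqrt3$ for the forms of Theorem \ref{ThmOne}. The model does not apply in integral weight. There $|\langle F_{p,1}\rangle|$ has order $|\lambda_f(p)|/\sqrt p$ for a newform, Lemma \ref{Half}(i) fails, and the conditional result of \cite{BH} points to the proportion $1$.

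\end{document}
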